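\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\cp}{\mathcal P}
\newcommand{\cs}{\mathcal S}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\sg}{\sigma_{\mathrm g}}
\newcommand{\sco}{\sigma_{\mathrm c}}
\newcommand{\avg}{\frac1N\sum_{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

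\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Selection in potential mean field games]{Finite agent equilibria of potential games need not select the mean field optimal control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean field control, potential mean field games, Nash system, selection of equilibria, propagation of chaos}
\subjclass[2020]{49N80, 91A16, 35Q89, 35L67}

\begin{document}

\begin{abstract}
We consider a nonconvex mean field control problem and the potential game that derives from it. We prove that the Markov equilibria of the $N$-agent game do not in general converge to optimal trajectories of the control problem. There are smooth data and an open set of initial distributions for which the whole sequence converges to a mean field equilibrium that is not optimal. We also identify the jump condition that replaces minimization of the potential. It fixes the speed of the surface across which the selected equilibrium changes, and it applies to nonpotential games as well. The proofs rest on an estimate for the Nash system that is uniform in $N$ and requires no monotonicity.
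\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A mean field control problem has two natural finite agent counterparts. In the first, a central planner steers all the agents. This model is well understood even when the costs are not convex. The planner's trajectories accumulate only at optimal flows of the limit problem \cite{lacker17}. Rates for the value functions were obtained in \cite{cecchin} on finite state spaces, in \cite{bcc} for regime-switching jump diffusions under a control shared by all agents, and in \cite{cdjs,ddj} for diffusions with individual controls. The optimal rate for Lipschitz costs is found in \cite{munoz}.

In the second model there is no planner. Each agent is charged its marginal cost and the agents play a Markov Nash equilibrium. The limit is a potential mean field game, whose equilibria are the critical points of the control problem \cite{ll,bc}. For smooth convex costs there is one equilibrium and the $N$-agent equilibria converge to it \cite{cdll}. Without convexity their limit points are weak mean field equilibria \cite{lacker20}, and the question is which ones occur.

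The natural guess, which we call the \emph{selection principle}, is that only minimizers of the control problem occur, as for the planner. Several results point this way. Markov equilibria select the entropy solution of the master equation in the symmetric two-state models of \cite{cdfp,bz}. Selection results for linear-quadratic models are proved in \cite{dft,cdi}, and submodular games are treated in \cite{submod}. On finite state spaces, minimizers are selected by a vanishing common noise \cite{cd22}. The derivative of the value function of the control problem is the unique weak solution of the master equation in the sense of \cite{cdweak}. To our knowledge, the question has remained open for Markov equilibria of diffusions.

We show that the selection principle is false. Corollary~\ref{cor:counter} gives a smooth potential on the circle and an open set of initial distributions for which the optimal flow is unique, while the $N$-agent equilibria converge to a different flow. The Hamiltonian may be quadratic, and the $N$-agent game may be an exact potential game. Moreover, when the controls are bounded, either of two competing equilibria can be made the limit by adding to each agent's cost a function of the other agents' states (Corollary~\ref{cor:either}). Such a term changes neither the potential nor the mean field equilibrium flows.

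The example is an instance of a general law. Suppose that the selected equilibrium changes from $\mu^-$ to $\mu^+$ across a surface in the space of times and measures, and let $u^\pm$ be the corresponding individual value functions. Theorem~\ref{thm:jump} computes the speed of this surface, for any horizon and whether or not the game is potential. The formula is simplest for the quadratic Hamiltonian. At a measure $m$ where the normal to the surface is the function $\psi$, the speed is the average of the normal velocities of $\mu^-$ and $\mu^+$ with weights $1-\rho$ and $\rho$, where
\begin{equation}\label{eq:rho}
\rho=\frac1\Lambda-\frac1{e^{\Lambda}-1},
\qquad
\Lambda=\frac{2\int (u^+-u^-)|D\psi|^2\,dm}{\int|D\psi|^2\,dm}.
\end{equation}
The control problem has the Rankine--Hugoniot weight $\rho=\frac12$, which corresponds to $\Lambda=0$. So the selection principle forces a scalar identity where two minimizers compete. This identity fails whenever all agents prefer the same one of the two (Corollary~\ref{cor:fail}).

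Informally, the mechanism is as follows. In the $N$-agent game the surface is a layer of width $1/N$. Inside it, moving a single agent changes the probability of the outcome $\mu^+$ at a rate of order one, and each agent uses this influence. The population leaves the layer at once, so the limit flows are ordinary mean field equilibria. The position of the layer, however, is decided by what happens inside it.

To make this rigorous we need a bound on the Nash system that survives in the layer. The uniform second order estimates that we know of require some form of monotonicity or a short horizon; see \cite{cdll,cr}. Proposition~\ref{prop:energy} requires neither. It lets us reduce the $N$ equations, up to a small error, to one scalar equation, which we compare with traveling waves.

Some of the ideas have earlier sources. That shocks of a nonconservative system depend on the way the system is approximated is classical \cite{dlm,hl}. That few agents can be pivotal on average is a known principle for large games \cite{as}. Traveling wave barriers are standard in front propagation \cite{bs}, and for the quadratic Hamiltonian we use Bernstein's method \cite{lsu}.

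We work on the torus, without the jumps and regime switches of \cite{bcc}. The Hamiltonian is either globally Lipschitz, as in \cite{cdll}, with costs of any size, or quadratic, with costs of small amplitude. We do not prove that the equilibria converge in every game. The jump condition is a necessary condition, and we prove convergence for threshold games on a short horizon, outside a thin band around the predicted surface.

The paper is organized as follows. Section~\ref{sec:prelim} contains the assumptions and defines two speeds. In Section~\ref{sec:MFC} we show that the first one governs the control problem. In Section~\ref{sec:finite} we estimate the Nash system and show that the second one governs the game. Section~\ref{sec:poc} proves propagation of chaos for threshold games and gives the counterexamples.

\section{Preliminaries}\label{sec:prelim}

\subsection{The control problem and the game}
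Fix $T>0$. Let $\cp$ be the set of probability measures on $\T^d=\R^d/\mathbb Z^d$ with the weak topology, and write $\la m,f\ra=\int f\,dm$. The data are a Hamiltonian $H:\R^d\to\R$ and costs $F,G:\T^d\times\cp\to\R$. The following is assumed throughout.

\begin{assumption}\label{hyp:main}
The functions $F$, $G$ and all their derivatives in $x$ are continuous on $\T^d\times\cp$. The function $H$ is smooth and $0<D^2H\le L\,I$ for a constant $L$. In addition, one of the following holds:
\begin{enumerate}
\item[(a)] $|DH|\le L$;
\item[(b)] $H(p)=\frac12|p|^2$ and $\|G\|_\infty+T\|F\|_\infty<\frac1{16}$.
\end{enumerate}
\end{assumption}

Neither case restricts the derivatives of the costs in the measure. An \emph{equilibrium} from $(t,m)$ is a solution $(u,\mu)$ on $[t,T]$ of
\begin{equation}\label{eq:MFG}
\begin{aligned}
&\pl_su+\tfrac12\Delta u-H(Du)+F(x,\mu_s)=0, && u(T,\cdot)=G(\cdot,\mu_T),\\
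&\pl_s\mu=\tfrac12\Delta\mu+\dv\big(\mu\,DH(Du)\big), && \mu_t=m.
\end{aligned}
\end{equation}
By the maximum principle and parabolic regularity, $u(s,\cdot)$ and $\pl_su(s,\cdot)$ are bounded in every $C^j(\T^d)$, uniformly over $s$ and over all equilibria.

The game is \emph{potential} if $F$ and $G$ are linear functional derivatives of functions $\cf,\cg:\cp\to\R$, that is,
\[
\cg(m')-\cg(m)=\int_0^1\big\la m'-m,\,G(\cdot,m+r(m'-m))\big\ra\,dr,
\]
and likewise for $\cf$. Adding a continuous function of $m$ to $G$ changes neither $\cg$ nor the equilibrium flows. Let $H^*$ be the convex conjugate of $H$. The mean field control problem is to minimize, over bounded measurable feedbacks $\al$,
\begin{equation}\label{eq:J}
J(t,m;\al)=\int_t^T\big(\la\mu_s,H^*(\al_s)\ra+\cf(\mu_s)\big)\,ds+\cg(\mu_T),
\end{equation}
where $\pl_s\mu=\frac12\Delta\mu+\dv(\mu\al)$ and $\mu_t=m$. Thus an agent using $\al$ has drift $-\al$. We denote by $\cm(t,m)$ the set of equilibrium flows whose feedback $DH(Du)$ attains the infimum. It is classical that every optimal flow is of this form \cite{ll,bc}, although our proofs do not use this fact.

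\subsection{State space and fronts}
Fix an integer $\ell>d/2+2$ and let $\|\cdot\|$ be the norm of the Sobolev space $H^{-\ell}(\T^d)$. It metrizes the compact space $\cp$, and $x\mapsto\delta_x$ is of class $C^2$ for it. A flow started at time $t$ is extended as a constant on $[0,t]$, and flows converge in $C([0,T];\cp)$.

\begin{definition}\label{def:front}
Let $\ck$ assign a set of flows to each $(t,m)$. Let $t_0<T$ and let $(u^\pm,\mu^\pm)$ be two equilibria from $(t_0,m_0)$. We say that $\ck$ has a front at $(t_0,m_0)$ between $\mu^-$ and $\mu^+$, with normal $\psi\in C^\infty(\T^d)$ and speed $\sigma\in\R$, if the following hold.
\begin{enumerate}
\item[(i)] $\ck(t_0,m_0)\subset\{\mu^-,\mu^+\}$.
\item[(ii)] If $(t_n,m_n)\to(t_0,m_0)$ with $t_n\ge t_0$ and $(t_n,m_n)\ne(t_0,m_0)$, and if $\mu^n\in\ck(t_n,m_n)$, then
\[
\liminf_{n\to\infty}\ \pm\frac{\la m_n-m_0,\psi\ra-\sigma(t_n-t_0)}{t_n-t_0+\|m_n-m_0\|}>0
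\quad\Longrightarrow\quad \mu^n\to\mu^\pm .
\]
\end{enumerate}
\end{definition}

In words, the surface between the two regions has a tangent hyperplane at $(t_0,m_0)$. No other regularity is required.

\subsection{Two speeds}
\begin{notation}\label{not:speeds}
Let $u^\pm$ solve, on an interval $I=[\underline t,T]$,
\begin{equation}\label{eq:upm}
\pl_su^\pm+\tfrac12\Delta u^\pm-H(Du^\pm)+f^\pm=0,\qquad u^\pm(T,\cdot)=g^\pm,
\end{equation}
where $f^\pm(s,x)$, $g^\pm(x)$ and all their derivatives in $x$ are continuous. Put $\theta=u^+-u^-$. Given $t_0\in I$, $m_0\in\cp$ and $\psi\in C^\infty(\T^d)$, set $\gamma=\la m_0,|D\psi|^2\ra$ and
\begin{equation}\label{eq:beta}
\beta(y,q)=\Big\la m_0,\ \tfrac12\Delta\psi-DH\big(Du^-+yD\theta+q\,\theta D\psi\big)\cdot D\psi\Big\ra,
\end{equation}
with $u^-$ and $\theta$ evaluated at time $t_0$. Finally, let
\[
\beta^-=\beta(0,0),\qquad \beta^+=\beta(1,0),\qquad \sco=\int_0^1\beta(y,0)\,dy .
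\]
\end{notation}

The number $\beta^\pm$ is the rate of change of $\la\mu_s,\psi\ra$ at $(t_0,m_0)$ under the feedback $DH(Du^\pm)$. We will assume that
\begin{equation}\label{eq:mono}
y\mapsto\beta(y,0)\ \text{ is strictly increasing on }[0,1],
\end{equation}
which implies $\gamma>0$. For potential games we will have $D\psi=-D\theta(t_0,\cdot)$. In that case \eqref{eq:mono} is equivalent to $\gamma>0$, and
\begin{equation}\label{eq:RH}
\sco=\big\la m_0,\ \tfrac12\Delta\psi+H(Du^+(t_0,\cdot))-H(Du^-(t_0,\cdot))\big\ra .
\end{equation}

\begin{lemma}\label{lem:profile}
Assume \eqref{eq:mono}. There is a unique number $\sg$ for which the problem
\begin{equation}\label{eq:profile}
\tfrac\gamma2\,Q'(y)=\sg-\beta(y,Q(y)),\qquad Q(0)=Q(1)=0,
\end{equation}
has a solution. Moreover:
\begin{enumerate}
\item[(i)] $Q>0$ on $(0,1)$ and $\beta^-<\sg<\beta^+$.
\item[(ii)] If $\theta(t_0,\cdot)>0$ holds $m_0$-a.e.\ on $\{D\psi\neq0\}$, then $\sg<\sco$. If $\theta(t_0,\cdot)<0$ there, then $\sg>\sco$.
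\item[(iii)] If $H(p)=\frac12|p|^2$, then $\sg=(1-\rho)\beta^-+\rho\beta^+$, with $\rho$ given by \eqref{eq:rho} at $(t_0,m_0)$. In this case $\sg=\sco$ if and only if $\Lambda=0$.
\item[(iv)] Let $\sg(c)$ be the speed obtained when a constant $c$ is added to $u^+$. Then $\sg(c)$ is strictly decreasing. If $D\psi=-D\theta(t_0,\cdot)$, then $\sg(c)\to\beta^\mp$ as $c\to\pm\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_\sigma$ solve $\frac\gamma2Q'=\sigma-\beta(y,Q)$ with $Q(0)=0$. Since $\pl_q\beta$ is bounded, the linearized equation shows that $\pl_\sigma Q_\sigma(1)$ is bounded below by a positive constant. Hence $Q_\sigma(1)=0$ for exactly one $\sigma$.

For the solution of \eqref{eq:profile}, write $\beta(y,Q(y))=\beta(y,0)-\lambda(y)Q(y)$, where
\[
\lambda(y)=\int_0^1\Big\la m_0,\ \theta\,D\psi\cdot D^2H\big(Du^-+yD\theta+rQ(y)\theta D\psi\big)D\psi\Big\ra\,dr .
\]
With $\omega(y)=\exp(-\frac2\gamma\int_0^y\lambda)$ we get
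\begin{equation}\label{eq:Qint}
\tfrac\gamma2\,\omega(y)Q(y)=\int_0^y\omega(z)\big(\sg-\beta(z,0)\big)\,dz .
\end{equation}
The integral vanishes at $y=1$. By \eqref{eq:mono}, the integrand is therefore first positive and then negative, which gives (i). Integrating \eqref{eq:profile} gives $\sg=\sco-\int_0^1\lambda Q$, hence (ii). For the quadratic Hamiltonian, $\lambda=\gamma\Lambda/2$ and $\beta(\cdot,0)$ is affine. So (iii) follows from the last identity and from \eqref{eq:Qint} at $y=1$.

For (iv), denote the dependence on $c$ by a subscript. When $q>0$, $\beta_c(y,q)$ is strictly decreasing in $c$. If $c'>c$ and $\sg(c')\ge\sg(c)$, then $Q_c$ is a strict subsolution on $(0,1)$ of the equation for $Q_{c'}$. This gives $Q_{c'}(1)>Q_c(1)$, which is false.

Now let $D\psi=-D\theta$, so that
\[
\beta_c(y,q)=\Big\la m_0,\ \tfrac12\Delta\psi+DH\big(Du^-+(y-q(\theta+c))D\theta\big)\cdot D\theta\Big\ra .
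\]
Take $c>\|\theta\|_\infty$ and put $q_c=1/(c-\|\theta\|_\infty)$. By convexity of $H$, we have $\beta_c(y,q)\le\beta(y,0)$ for $q\ge0$, and $\beta_c(y,q)\le\beta^-$ for $q\ge q_c$. Suppose that $\sg(c)\ge\beta^-+2\ep$ for all $c$, with $\ep>0$. Choose $y_0\in(0,1)$ with $\beta(y_0,0)\le\beta^-+\ep$. Then $Q_c(y_0)\ge2\ep y_0/\gamma>q_c$ for large $c$. Since $Q_c'>0$ wherever $Q_c\ge q_c$, we get $Q_c(1)>0$, a contradiction. The limit as $c\to-\infty$ follows from Remark~\ref{rem:sym}.
\end{proof}

\begin{remark}\label{rem:sym}
Exchanging $u^+$ with $u^-$ and replacing $\psi$ by $-\psi$ changes $\beta(y,q)$, $Q(y)$ and $\sg$ into $-\beta(1-y,q)$, $Q(1-y)$ and $-\sg$.
\end{remark}

\section{Mean field control problem}\label{sec:MFC}

The fronts of the control problem move at speed $\sco$. This is the familiar Rankine--Hugoniot condition for a Hamilton--Jacobi equation. We prove it in the form that we need.

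\begin{proposition}\label{prop:MFC}
Let the game be potential, let $t_0<T$, and suppose that $\cm(t_0,m_0)$ consists of two flows $\mu^\pm$, with value functions $u^\pm$. Then $\cm$ has a front at $(t_0,m_0)$ between $\mu^-$ and $\mu^+$, with normal $\psi=-\theta(t_0,\cdot)$ and speed $\sco$.
\end{proposition}

\begin{proof}
Let $(t_n,m_n)$ be as in Definition~\ref{def:front}(ii). Put $\tau_n=t_n-t_0$ and $h_n=\tau_n+\|m_n-m_0\|$.

\smallskip\noindent
\emph{Step 1: Expansion of the cost.} Let $(u,\mu)$ be an equilibrium from $(t_0,m_0)$ and let $u_0=u(t_0,\cdot)$. Suppose that $u^n\to u$ in $C([t_0,T];C^j)$ for every $j$, and set $\al^n=DH(Du^n)$. We claim that
\begin{multline}\label{eq:expand}
J(t_n,m_n;\al^n)-J(t_0,m_0;\al^n)\\
=\la m_n-m_0,u_0\ra-\tau_n\big\la m_0,\tfrac12\Delta u_0-H(Du_0)\big\ra-\tau_n\cf(m_0)+o(h_n).
\end{multline}
Let $m_n'$ be the value at time $t_n$ of the flow driven by $\al^n$ from $(t_0,m_0)$, and let $\al_0=DH(Du_0)$. Then $\|m_n'-m_0\|\le C\tau_n$ and
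\begin{align*}
\la m_n'-m_0,u_0\ra&=\tau_n\big\la m_0,\tfrac12\Delta u_0-\al_0\cdot Du_0\big\ra+o(\tau_n),\\
J(t_0,m_0;\al^n)-J(t_n,m_n';\al^n)&=\tau_n\big(\la m_0,H^*(\al_0)\ra+\cf(m_0)\big)+o(\tau_n).
\end{align*}
For a fixed feedback the flow is affine in its initial value. Therefore
\[
J(t_n,m_n;\al^n)-J(t_n,m_n';\al^n)=\int_0^1\la m_n-m_n',w^{n,r}(t_n,\cdot)\ra\,dr,
\]
where $w^{n,r}$ solves
\[
\pl_sw+\tfrac12\Delta w-\al^n\cdot Dw+H^*(\al^n)+F(\cdot,\nu_s)=0,\qquad w(T,\cdot)=G(\cdot,\nu_T),
\]
and $\nu$ is the flow driven by $\al^n$ from $(t_n,m_n'+r(m_n-m_n'))$. These flows tend to $\mu$, and $u$ solves the limiting linear equation. Hence $w^{n,r}(t_n,\cdot)\to u_0$ in $H^\ell$, uniformly in $r$. Since $H^*(\al_0)=\al_0\cdot Du_0-H(Du_0)$, the three identities give \eqref{eq:expand}.

\smallskip\noindent
\emph{Step 2: Comparison of the two branches.} Let $\mu^n\in\cm(t_n,m_n)$. Extend its value function $u^n$ and its feedback $\al^n$ as constants in time on $[t_0,t_n]$. By the uniform bounds on equilibria, every subsequence has a further subsequence that converges, in the sense of Step 1, to an equilibrium from $(t_0,m_0)$. With $\al^+=DH(Du^+)$, optimality gives
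\[
J(t_n,m_n;\al^n)\le J(t_n,m_n;\al^+),\qquad J(t_0,m_0;\al^+)\le J(t_0,m_0;\al^n).
\]
By the first inequality the limit flow is optimal, so it is $\mu^+$ or $\mu^-$. Suppose that it is $\mu^-$. Apply \eqref{eq:expand} to $\al^+$ and to $\al^n$, subtract, and use both inequalities and \eqref{eq:RH}. This gives
\[
\la m_n-m_0,\psi\ra-\sco\tau_n\le o(h_n)
\]
along the subsequence. This proves the implication in Definition~\ref{def:front}(ii) with the plus sign. The other one is symmetric.
\end{proof}

\section{Finite agent game}\label{sec:finite}

\subsection{Problem setup and a priori estimate}
For $\bx=(x_1,\dots,x_N)\in(\T^d)^N$, let $m^N_\bx=\frac1N\sum_k\delta_{x_k}$ and $m^{N,i}_\bx=\frac1{N-1}\sum_{k\ne i}\delta_{x_k}$. We write $D_i$ and $\Delta_i$ for the gradient and the Laplacian in $x_i$, and $\nabla=(D_1,\dots,D_N)$. Matrices carry the Frobenius norm.

Given independent Brownian motions $B^1,\dots,B^N$, agent $i$ chooses a feedback $\al^i$, moves according to
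\begin{equation}\label{eq:SDE}
dX^i_s=-\al^i(s,\bX_s)\,ds+dB^i_s,
\end{equation}
and minimizes $\E[\int_t^T(H^*(\al^i(s,\bX_s))+F^i(\bX_s))\,ds+G^i(\bX_T)]$. The dependence on $N$ is mostly left out of the notation.

\begin{assumption}\label{hyp:N}
The functions $F^i$ and $G^i$ are smooth. There is a sequence $\ep_N\to0$ such that, for all $i$ and $\bx$,
\[
|G^i(\bx)-G(x_i,m^N_\bx)|+|D_iG^i(\bx)-D_xG(x_i,m^N_\bx)|\le\ep_N,
\]
and the same holds for $F^i$ and $F$.
\end{assumption}

For smooth $G$ this covers the usual choices $G(x_i,m^{N,i}_\bx)$ and $G(x_i,m^N_\bx)$. The Nash system is
\begin{equation}\label{eq:Nash}
\pl_tv^i+\tfrac12\sum_k\Delta_kv^i-H(D_iv^i)-\sum_{k\ne i}DH(D_kv^k)\cdot D_kv^i+F^i=0,\qquad v^i(T,\cdot)=G^i .
\end{equation}
In case (a) it is a semilinear parabolic system with linear growth in the gradient. It has a unique classical solution, which is smooth \cite{lsu,cdll}. The same holds in case (b) for large $N$: one modifies $H$ outside a large ball, and the first bound in \eqref{eq:energy} below shows, by continuation backward from $T$, that $D_iv^i$ stays in that ball. We set
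\[
p^i=D_iv^i,\qquad \al^i=DH(p^i).
\]
These feedbacks form a Markov Nash equilibrium. From now on $\bX$ denotes the corresponding solution of \eqref{eq:SDE}, and $\mu^N_s=m^N_{\bX_s}$.

\begin{definition}\label{def:S}
Consider all sequences of initial conditions $(t_N,\bx^N)$ with $t_N\ge t$ and $(t_N,m^N_{\bx^N})\to(t,m)$, as $N\to\infty$ along any subsequence. The set $\cs(t,m)$ of selected flows is the union of the supports of all limit points of the laws of $\mu^N$. A potential game satisfies the selection principle at $(t,m)$ if $\cs(t,m)\subset\cm(t,m)$.
\end{definition}

\begin{notation}
We put
\[
\cl=\pl_t+\tfrac12\sum_k\Delta_k-\sum_k\al^k\cdot D_k,
\qquad
b_i=\Big(\sum_k|D_i\al^k|^2\Big)^{1/2}.
\]
Thus $b_i$ measures how all the agents react to the position of agent $i$. The symbol $\E$ refers to $\bX$ started from a given point $(t,\bx)$, and $\E\int h$ means $\E\int_t^Th(s,\bX_s)\,ds$. By It\^o's formula, $\E\,h(T,\bX_T)=h(t,\bx)+\E\int\cl h$.
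\end{notation}

Equation \eqref{eq:Nash} and its derivative in $x_i$ read
\begin{equation}\label{eq:Lv}
\cl v^i=H(p^i)-\al^i\cdot p^i-F^i,
\qquad
\cl p^i=\sum_{k\ne i}(D_i\al^k)D_kv^i-D_iF^i,
\end{equation}
where $(D_i\al^k)\xi=D_i(\al^k\cdot\xi)$ for a fixed vector $\xi$. The maximum principle gives
\begin{equation}\label{eq:sup}
|v^i|\le\|G^i\|_\infty+T\big(\|F^i\|_\infty+|H(0)|\big).
\end{equation}

\begin{proposition}\label{prop:energy}
There is a constant $C$, depending only on $H$, $T$ and bounds on $F$, $G$, $D_xF$, $D_xG$, such that for all large $N$ and all $(t,\bx)$,
\begin{equation}\label{eq:energy}
\avg|\al^i(t,\bx)|^2\le C,
\qquad
\avg\E\int b_i^2\le C .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Lv}, $|\cl p^i|\le b_i|\nabla v^i|+C$. The equation for $p^i$ dissipates $|\nabla\al^i|^2$, which does not control $b_i^2$. But the two quantities have the same sum:
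\begin{equation}\label{eq:transpose}
\sum_i|\nabla\al^i|^2=\sum_{i,k}|D_k\al^i|^2=\sum_ib_i^2 .
\end{equation}

\noindent
\emph{Case (a).} The first bound is immediate. By \eqref{eq:Lv} and \eqref{eq:sup},
\[
\cl\big((v^i)^2\big)\ge|\nabla v^i|^2-C(1+|p^i|)\ge\tfrac12|\nabla v^i|^2-C,
\]
so $\E\int|\nabla v^i|^2\le C$. Let $\tilde H(p)=H(p)-H(0)-DH(0)\cdot p$, so that $\tilde H\ge0$ and $|D\tilde H|\le2L$. Since $|D^2H\,\xi|^2\le L\,\xi\cdot D^2H\,\xi$, we have
\[
\cl\big(\tilde H(p^i)\big)\ge\frac1{2L}|\nabla\al^i|^2-2Lb_i|\nabla v^i|-C
\ge\frac1{2L}|\nabla\al^i|^2-\frac1{4L}b_i^2-4L^3|\nabla v^i|^2-C .
\]
Sum over $i$, use \eqref{eq:transpose} and apply It\^o's formula. As $p^i(T,\cdot)=D_iG^i$ is bounded, we obtain the second bound.

\smallskip\noindent
\emph{Case (b).} Here $\al^i=p^i$, and $|v^i|\le\frac1{16}$ for large $N$. Let $h(v)=1+8v^2$. On this range, $1\le h\le\frac{33}{32}$ and $|h'|\le1$. We have
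\[
\cl\big(h(v^i)|p^i|^2\big)=h\big(|\nabla p^i|^2+2p^i\cdot\cl p^i\big)+|p^i|^2\big(h'\cl v^i+8|\nabla v^i|^2\big)+h'\,\nabla v^i\cdot\nabla|p^i|^2 .
\]
Put $c_i=|p^i||\nabla v^i|$. Since $|\cl v^i|\le\frac12|\nabla v^i|^2+C$, the right side is at least
\[
|\nabla p^i|^2-2hb_ic_i-2|\nabla p^i|c_i+\tfrac{15}2c_i^2-C(1+|p^i|^2).
\]
Now $2hb_ic_i\le\frac14b_i^2+5c_i^2$ and $2|\nabla p^i|c_i\le\frac12|\nabla p^i|^2+2c_i^2$. By \eqref{eq:transpose}, the sum $S=\sum_ih(v^i)|p^i|^2$ satisfies
\[
\cl S\ge\tfrac14\sum_ib_i^2-C(N+S),\qquad S(T,\cdot)\le CN .
\]
The maximum principle gives $S\le CN$, and It\^o's formula then gives the second bound.
\end{proof}

\begin{remark}\label{rem:tight}
By the first bound in \eqref{eq:energy}, the $H^{-\ell}$-valued process $\mu^N$ is the sum of a uniformly Lipschitz path and a martingale whose second moment is $O(1/N)$. Hence the laws of $\mu^N$ are tight in $C([0,T];\cp)$.
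\end{remark}

\subsection{The equilibrium feedback near a front}
Let $u^\pm$ be as in \eqref{eq:upm}. For $y\in[0,1]$ write $f^y=(1-y)f^-+yf^+$ and $g^y=(1-y)g^-+yg^+$. Let $\chi:\cp\to[0,1]$ be a smooth function of the integral of a smooth function, and set
\begin{equation}\label{eq:phi}
\phi(t,\bx)=\E\,\chi(\mu^N_T).
\end{equation}
We think of $\phi$ as the probability that the costs turn out to be $f^+,g^+$ rather than $f^-,g^-$. It is smooth and satisfies
\begin{equation}\label{eq:Lphi}
\cl\phi=0,\qquad \cl D_i\phi=\sum_k(D_i\al^k)D_k\phi,\qquad \sum_i\E\int|D_i\phi|^2\le1 .
\end{equation}
With $\phi_s=\phi(s,\bX_s)$, define
\begin{multline}\label{eq:E}
\ce(t,\bx)=\E\Big[\int_t^T\Big(\phi_s(1-\phi_s)+\big\|F(\cdot,\mu^N_s)-f^{\phi_s}(s,\cdot)\big\|_{C^1}\Big)ds\\
+\big\|G(\cdot,\mu^N_T)-g^{\phi_T}\big\|_{C^1}\Big].
\end{multline}
A subscript $i$ on a function of $(s,x)$ means evaluation at $(s,x_i)$. Define $e^i$ by
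\begin{equation}\label{eq:e}
p^i=Du^-_i+\phi\,D\theta_i+\theta_i\,D_i\phi+e^i .
\end{equation}
The first two terms are the expected marginal cost of an agent who takes $\phi$ as given. The third is the agent's stake in the outcome multiplied by its influence on the outcome.

\begin{proposition}\label{prop:feedback}
Uniformly in $(t,\bx)\in I\times(\T^d)^N$, as $N\to\infty$,
\[
\avg|e^i(t,\bx)|\le C\sqrt{\ce(t,\bx)}+o(1).
\]
The constant $C$ depends only on $f^\pm$, $g^\pm$ and the quantities listed in Proposition~\ref{prop:energy}. In particular it does not depend on $\chi$.
\end{proposition}

The proof uses the following standard estimate.

\begin{lemma}\label{lem:cosh}
Let $r$ be of class $C^{1,2}$, with $|r|\le K$ and $|\cl r|\le L|\nabla r|^2+\varsigma$, where $\varsigma\ge0$. Then
\[
\E\int|\nabla r|^2\le C_{K,L}\Big(\E|r(T,\bX_T)|+\E\int\varsigma\Big).
\]
\end{lemma}

\begin{proof}
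Let $h(r)=\cosh(4Lr)-1$. Then $\frac12h''-L|h'|\ge4L^2$, so $\cl(h(r))\ge4L^2|\nabla r|^2-C\varsigma$. Apply It\^o's formula and use $0\le h(r)\le C|r|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:feedback}]
Fix $(t,\bx)$ and let
\[
\ce'=\ce(t,\bx)+\ep_N+N^{-1/2}+\max_i\|D_i\phi(T,\cdot)\|_\infty .
\]
The last term is $O(1/N)$, so $\ce'=\ce+o(1)$, and $\ce'\le C$ for large $N$. By \eqref{eq:Lphi},
\begin{equation}\label{eq:small}
\avg\E\int\big(|D_i\phi|^2+|D_i\phi|\big)\le C\ce' .
\end{equation}
Introduce
\[
r^i=v^i-u_i^--\phi\,\theta_i,\qquad P^i=Du^-_i+\phi\,D\theta_i,\qquad w^i=p^i-P^i=D_ir^i+\theta_iD_i\phi .
\]

\noindent
\emph{Step 1: Bound on $\nabla r^i$ and $w^i$.} Let
\[
R^\pm=H(Du_i^\pm)-H(p^i)-\al^i\cdot(Du_i^\pm-p^i),
\]
so that $0\le R^\pm\le\frac L2|Du_i^\pm-p^i|^2$. By \eqref{eq:upm} and \eqref{eq:Lv},
\begin{equation}\label{eq:Luv}
\cl(u_i^\pm-v^i)=R^\pm+F^i-f_i^\pm .
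\end{equation}
Since $-r^i=(1-\phi)(u_i^--v^i)+\phi(u_i^+-v^i)$ and $\cl\phi=0$, we get
\[
-\cl r^i=(1-\phi)R^-+\phi R^++F^i-f_i^\phi+D\theta_i\cdot D_i\phi .
\]
Also $(1-\phi)|Du_i^--p^i|^2+\phi|Du_i^+-p^i|^2=|w^i|^2+\phi(1-\phi)|D\theta_i|^2$. Therefore
\[
|\cl r^i|\le L|D_ir^i|^2+C\big(|D_i\phi|^2+|D_i\phi|+\phi(1-\phi)\big)+|F^i-f_i^\phi| .
\]
The function $r^i$ is bounded and equals $G^i-g_i^\phi$ at time $T$. Lemma~\ref{lem:cosh} and \eqref{eq:small} give
\begin{equation}\label{eq:step1}
\avg\E\int\big(|\nabla r^i|^2+|w^i|^2\big)\le C\ce' .
\end{equation}

\noindent
\emph{Step 2: Freezing the stakes.} Let $\bar\theta_i$ be the constant $\theta(t,x_i)$. Put $\zeta_i=(\theta_i-\bar\theta_i)^2$ and $q=\phi(1-\phi)$. Then $\cl q=-|\nabla\phi|^2$ and $|\cl\zeta_i|\le C(1+|\al^i|)$, so
\[
\cl(\zeta_iq)\le-\zeta_i|\nabla\phi|^2+Cq(1+|\al^i|)+C|D_i\phi| .
\]
The product $\zeta_iq$ is nonnegative and vanishes at $(t,\bx)$. Apply It\^o's formula and average over $i$. The first bound in \eqref{eq:energy} and \eqref{eq:small} give
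\begin{equation}\label{eq:step2}
\avg\E\int(\theta_i-\bar\theta_i)^2|\nabla\phi|^2\le C\ce' .
\end{equation}

\noindent
\emph{Step 3: Bound on $e^i$.} Let $Y^i=p^i-P^i-\bar\theta_iD_i\phi$. Then $Y^i(t,\bx)=e^i(t,\bx)$ and $\E|Y^i(T,\bX_T)|\le C\ce'$. For $k\ne i$ we have $D_kv^i=D_kr^i+\theta_iD_k\phi$. Hence, by \eqref{eq:Lv} and \eqref{eq:Lphi},
\begin{equation}\label{eq:LY}
\cl Y^i=\sum_{k\ne i}(D_i\al^k)\big(D_kr^i+(\theta_i-\bar\theta_i)D_k\phi\big)-\bar\theta_i(D_i\al^i)D_i\phi-\big(\cl P^i+D_iF^i\big).
\end{equation}
The first two terms together are bounded by
\[
b_i\big(|\nabla r^i|+|\theta_i-\bar\theta_i||\nabla\phi|+C|D_i\phi|\big).
\]
By the Cauchy--Schwarz inequality, the second bound in \eqref{eq:energy}, and \eqref{eq:small}, \eqref{eq:step1}, \eqref{eq:step2}, they contribute at most $C\sqrt{\ce'}$ to $\avg\E\int|\cl Y^i|$.

For the last term of \eqref{eq:LY}, differentiating \eqref{eq:upm} gives
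\[
\cl Du_i^\pm=D^2u_i^\pm\big(DH(Du_i^\pm)-\al^i\big)-Df_i^\pm .
\]
Moreover $\cl P^i=(1-\phi)\cl Du_i^-+\phi\,\cl Du_i^++D^2\theta_iD_i\phi$. Since $Du_i^--p^i=-\phi D\theta_i-w^i$ and $Du_i^+-p^i=(1-\phi)D\theta_i-w^i$, we obtain
\[
|\cl P^i+D_iF^i|\le C\big(|w^i|+\phi(1-\phi)+|D_i\phi|\big)+\big|D_iF^i-(1-\phi)Df_i^--\phi Df_i^+\big| .
\]
This also contributes at most $C\sqrt{\ce'}$. It\^o's formula for $Y^i$ now yields $\avg|e^i(t,\bx)|\le C\sqrt{\ce'}$.
\end{proof}

\subsection{The jump condition}
When the errors $e^i$ are small, \eqref{eq:e} turns $\cl\phi=0$ into a nearly closed scalar equation. The next lemma shows that its fronts move at speed $\sg$. We use Notation~\ref{not:speeds} and assume \eqref{eq:mono}.

\begin{lemma}\label{lem:barrier}
For every $A\ge1$ there is $R>A$, and then for every $\ep\in(0,1)$ there is $\eta>0$, with the following property. Let $0<\tau\le\eta$, $|a|\le A$ and $t_0\in[t_1-\tau,t_1]\subset I$. Put
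\[
\cd^N=\{\bx:\|m^N_\bx-m_0\|\le R\tau\},
\]
and suppose that for all large $N$,
\begin{equation}\label{eq:eta}
\avg|e^i|\le\eta\quad\text{on }[t_1-\tau,t_1]\times\cd^N .
\end{equation}
Let $t_N\ge t_1-\tau$ and $(t_N,m^N_{\bx^N})\to(t_1-\tau,m)$, where $\|m-m_0\|\le A\tau$.
\begin{enumerate}
\item[(i)] Suppose that $\phi(t_1,\cdot)\to1$ uniformly on $\{\bx\in\cd^N:\la m^N_\bx-m_0,\psi\ra\ge a\tau\}$. If $\la m-m_0,\psi\ra\ge(a-\sg+\ep)\tau$, then $\phi(t_N,\bx^N)\to1$.
\item[(ii)] Suppose that $\phi(t_1,\cdot)\to0$ uniformly on $\{\bx\in\cd^N:\la m^N_\bx-m_0,\psi\ra\le a\tau\}$. If $\la m-m_0,\psi\ra\le(a-\sg-\ep)\tau$, then $\phi(t_N,\bx^N)\to0$.
\end{enumerate}
The constant $R$ depends only on $A$, $H$, $u^\pm$, $t_0$, $m_0$ and $\psi$. The constant $\eta$ depends only on these and on $\ep$.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $1-\phi$ and exchanging $u^+$ with $u^-$ leaves $e^i$ unchanged. By Remark~\ref{rem:sym}, it is enough to prove (i).

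\smallskip\noindent
\emph{Step 1: The barrier.} Let $W:\R\to(0,1)$ solve $W'=Q(W)$ with $W(0)=\frac12$. By Lemma~\ref{lem:profile}(i), $W$ increases from $0$ to $1$. Let $K=\|\psi\|_{H^\ell}+1$. Fix a smooth function $\Xi$ that vanishes on $(-\infty,0]$ and satisfies $0\le\Xi'\le K$, with $\Xi'=K$ on $[1,\infty)$. For a constant $M>0$ to be chosen, define
\begin{multline*}
\Phi(t,\nu)=\la\nu-m_0,\psi\ra-\big(a+\tfrac\ep3\big)\tau+\big(\sg-\tfrac\ep3\big)(t_1-t)\\
-\tau\,\Xi\Big(\frac{\sqrt{\tau^2+\|\nu-m_0\|^2}+M(t_1-t)}{\tau}-A-M-1\Big).
\end{multline*}
For $\eta'\in(0,\eta]$, set $\underline\phi(t,\bx)=W\big(N\Phi(t,m^N_\bx)\big)-\eta'$.

Let $\xi\in[0,K]$ be the value of $\Xi'$ at the argument above, with $\nu=m^N_\bx$. The derivative of $\Phi$ in $\nu$ is $\psi-\xi\vartheta$, for some $\vartheta$ in the unit ball of $H^\ell$. Put $n=D\psi-\xi D\vartheta$, so that $\|n-D\psi\|_{C^1}\le C\xi$. The second derivative of $\Phi$ on $H^{-\ell}$ is $O(1/\tau)$. With $y=W(N\Phi)$ we therefore have $D_i\underline\phi=Q(y)n(x_i)$ and
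\begin{multline}\label{eq:Lbar}
\frac{\cl\underline\phi}{NQ(y)}=-\sg+\frac\ep3+M\xi+\frac12\la\nu,\dv n\ra-\avg\al^i\cdot n(x_i)\\
+\frac12Q'(y)\la\nu,|n|^2\ra+O\Big(\frac1{N\tau}\Big).
\end{multline}

\noindent
\emph{Step 2: Contact points.} Consider a point of $[t_1-\tau,t_1]\times\cd^N$ at which $\phi=\underline\phi$ and $\nabla\phi=\nabla\underline\phi$. By \eqref{eq:e}, \eqref{eq:eta} and the Lipschitz continuity of $DH$,
\[
\avg\al^i\cdot n(x_i)=\Big\la\nu,\ DH\big(Du^-+yD\theta+Q(y)\theta n\big)\cdot n\Big\ra+O(\eta),
\]
with $u^-$ and $\theta$ evaluated at time $t$. Insert this in \eqref{eq:Lbar}. Replacing $n$ by $D\psi$ everywhere costs at most $C_0\xi$, where $C_0$ does not depend on $M$ or $R$. We take $M=C_0$. Replacing $(t,\nu)$ by $(t_0,m_0)$ costs a term $o_\tau(1)$ that, for fixed $R$, tends to zero with $\tau$, uniformly in $y$ and $N$. By \eqref{eq:profile},
\begin{align*}
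\frac{\cl\underline\phi}{NQ(y)}&\ge-\sg+\frac\ep3+\beta(y,Q(y))+\frac\gamma2Q'(y)-C\eta-o_\tau(1)-\frac C{N\tau}\\
&=\frac\ep3-C\eta-o_\tau(1)-\frac C{N\tau}.
\end{align*}
Once $R$ is fixed, we can thus choose $\eta$ so that $\cl\underline\phi>0$ at every such point, for all large $N$.

\smallskip\noindent
\emph{Step 3: Comparison.} We have $\Xi(z)\ge K(z-1)$. Hence, if $\|\nu-m_0\|=R\tau$,
\[
\Phi(t,\nu)/\tau\le(K-1)R+A+|\sg|-K(R-A-M-2).
\]
Fix $R>A$ so large that the right side is at most $-1$. For large $N$ we then have $\underline\phi<0\le\phi$ wherever $\|m^N_\bx-m_0\|=R\tau$.

Next let $t=t_1$ and $\bx\in\cd^N$. If $\la m^N_\bx-m_0,\psi\ra\ge a\tau$, then $\phi>1-\eta'>\underline\phi$ for large $N$. Otherwise $\Phi\le-\ep\tau/3$, and again $\underline\phi<0\le\phi$ for large $N$.

Suppose that $\phi\le\underline\phi$ somewhere in $[t_1-\tau,t_1]\times\cd^N$, and take the largest time at which this happens. It is smaller than $t_1$. At that time, $\phi-\underline\phi$ has minimum zero, attained in the interior of $\cd^N$. At the minimum point the gradient of $\phi-\underline\phi$ vanishes, and its Laplacian and time derivative are nonnegative. So $\cl\underline\phi\le\cl\phi=0$, which contradicts Step 2.

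Thus $\phi>\underline\phi$ on $[t_1-\tau,t_1]\times\cd^N$. At $(t_1-\tau,m)$ the term containing $\Xi$ vanishes and $\Phi\ge\ep\tau/3$. Therefore $\liminf\phi(t_N,\bx^N)\ge1-\eta'$, and we let $\eta'\to0$.
\end{proof}

We can now prove the jump condition. The game need not be potential.

\begin{theorem}\label{thm:jump}
Suppose that $\cs$ has a front at $(t_0,m_0)$ between two equilibria $(u^\pm,\mu^\pm)$, with normal $\psi$ and speed $\sigma$. Assume \eqref{eq:mono} and $\mu^+_T\ne\mu^-_T$. Then $\sigma=\sg$.
\end{theorem}

\begin{proof}
We take $I=[t_0,T]$, $f^\pm(s,x)=F(x,\mu_s^\pm)$ and $g^\pm=G(\cdot,\mu_T^\pm)$. Choose $\chi$ equal to $1$ near $\mu^+_T$ and to $0$ near $\mu^-_T$.

\smallskip\noindent
\emph{Step 1: The outcome is decided immediately.} Let $t_N\ge t_0$ and $(t_N,m^N_{\bx^N})\to(t_0,m_0)$. We claim that $\ce(t_N,\bx^N)\to0$. By Remark~\ref{rem:tight} and Definition~\ref{def:front}(i), the distance from $\mu^N$ to $\{\mu^-,\mu^+\}$ tends to zero in probability. Let $Z^N$ be the indicator of the event that $\mu^N$ is closer to $\mu^+$. Then $\chi(\mu^N_T)-Z^N\to0$ in $L^1$.

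Fix $s>t_0$. Since $\beta^+\ne\beta^-$, there is $s'\in(t_0,s]$ with $\mu^+_{s'}\ne\mu^-_{s'}$. So, with probability tending to one, $Z^N$ agrees with a $\{0,1\}$-valued function of $\bX_{s'}$. Since $\phi_s$ is the conditional expectation of $\chi(\mu^N_T)$ given the past at time $s$, it follows that $\phi_s-Z^N\to0$ in $L^1$. Dominated convergence in \eqref{eq:E} proves the claim.

By a diagonal argument and Proposition~\ref{prop:feedback}, for any $R$ and $\eta$, condition \eqref{eq:eta} holds with $t_1=t_0+\tau$ for all small $\tau$.

\smallskip\noindent
\emph{Step 2: Identification of the speed.} Suppose that $\sigma<\sg$, and fix $\ep\in(0,1)$ with $2\ep<\sg-\sigma$. We apply Lemma~\ref{lem:barrier}(i) with $a=\sigma+\ep$, $A=|\sigma|+1$ and $t_1=t_0+\tau$. Consider the compact set of measures $\nu$ such that
\[
\|\nu-m_0\|\le R\tau,\qquad\la\nu-m_0,\psi\ra\ge a\tau .
\]
At $(t_1,\nu)$, the ratio in Definition~\ref{def:front}(ii) is at least $\ep/(1+R)$. Hence, if $\tau$ is small, $\chi(\mu_T)=1$ for all such $\nu$ and all $\mu\in\cs(t_1,\nu)$. By compactness and tightness, $\phi(t_1,\cdot)\to1$ uniformly on the corresponding configurations.

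Fix such a $\tau$. Since $a-\sg+\ep<0$, the lemma gives $\phi(t_0,\bx^N)\to1$ whenever $m^N_{\bx^N}$ converges to a measure close enough to $m_0$.

Let $x_*$ be a minimum point of $\psi$. Since $\gamma>0$, we have $\psi(x_*)<\la m_0,\psi\ra$. For $m_r=(1-r)m_0+r\delta_{x_*}$, the ratio in Definition~\ref{def:front}(ii) at $(t_0,m_r)$ is a negative constant. So, for small $r>0$, we have $\phi(t_0,\bx^N)\to0$ whenever $m^N_{\bx^N}\to m_r$. This is a contradiction. The case $\sigma>\sg$ is excluded in the same way, using Lemma~\ref{lem:barrier}(ii).
\end{proof}

\begin{corollary}\label{cor:fail}
In the setting of Proposition~\ref{prop:MFC}, assume that $\gamma>0$ and $\mu^+_T\ne\mu^-_T$. If the selection principle holds in a neighborhood of $(t_0,m_0)$, then $\sg=\sco$. In particular, with $\theta=\theta(t_0,\cdot)$:
\begin{enumerate}
\item[(i)] It fails in every such neighborhood if $\theta>0$ holds $m_0$-a.e., or if $\theta<0$ holds $m_0$-a.e.
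\item[(ii)] In case (b), it fails in every such neighborhood unless $\la m_0,\theta|D\theta|^2\ra=0$.
\item[(iii)] Consider the games with terminal cost $G(x,m)+c(m)$ that satisfy our assumptions. They all have the same potential, but the principle can hold near $(t_0,m_0)$ for at most one value of $c(\mu^+_T)-c(\mu^-_T)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\cs\subset\cm$ near $(t_0,m_0)$, then $\cs$ inherits the front of Proposition~\ref{prop:MFC}, and Theorem~\ref{thm:jump} applies. The three consequences follow from parts (ii)--(iv) of Lemma~\ref{lem:profile}. For the last one, note that $c$ shifts $\theta$ by $c(\mu^+_T)-c(\mu^-_T)$ and leaves $\sco$ unchanged.
\end{proof}

\section{Propagation of chaos}\label{sec:poc}

Corollary~\ref{cor:fail} does not say what the equilibria converge to. We now determine the limit for threshold games, with no hypothesis on $\cs$.

Fix $\psi,\kappa\in C^\infty(\T^d)$ and $m_0\in\cp$ with $\la m_0,\psi\ra=0$ and $\la m_0,|D\psi|^2\ra>0$. In case (b), assume that $\|\psi\|_\infty+\|\kappa\|_\infty<\frac1{16}$. Let $\Gamma:\R\to\R$ be smooth and convex, with $\Gamma(z)=\max(z,0)$ for $|z|\ge1$. For $\delta>0$, set
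\begin{equation}\label{eq:threshold}
F=0,\qquad G(x,m)=\big(\la m,\kappa\ra-\psi(x)\big)\chi(m),\qquad \chi(m)=\Gamma'\Big(\frac{\la m,\psi\ra}\delta\Big).
\end{equation}
For $\kappa=0$, each agent receives the reward $\psi(X^i_T)$ provided that the population average of $\psi$ ends above a smoothed threshold. For every $\kappa$, the game has the smooth potential
\[
\cf=0,\qquad\cg(m)=-\delta\,\Gamma\big(\la m,\psi\ra/\delta\big).
\]
We use Notation~\ref{not:speeds} with $I=[0,T]$, $t_0=T$, $f^\pm=0$, $g^-=0$ and $g^+=\la m_0,\kappa\ra-\psi$. Then $D\psi=-D\theta(T,\cdot)$, so \eqref{eq:mono} holds. Neither $u^\pm$ nor the speeds depend on $\delta$.

\begin{theorem}\label{thm:poc}
For every $A\ge1$ and $\ep\in(0,1)$ there is $\tau_0>0$ with the following property. Let $0<\tau\le\tau_0$, $0<\delta\le\tau^2$ and $\|m-m_0\|\le A\tau$. Put $t=T-\tau$ and $z=-\la m,\psi\ra/\tau$, and let $\mu^\pm$ be the flow driven by $DH(Du^\pm)$ from $(t,m)$.
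\begin{enumerate}
\item[(i)] The flow $\mu^+$ is an equilibrium flow if $z\le\beta^+-\ep$, and $\mu^-$ is one if $z\ge\beta^-+\ep$.
\item[(ii)] The unique optimal flow of the control problem is $\mu^+$ if $z\le\sco-\ep$, and $\mu^-$ if $z\ge\sco+\ep$.
\item[(iii)] We have $\cs(t,m)=\{\mu^+\}$ if $z\le\sg-\ep$, and $\cs(t,m)=\{\mu^-\}$ if $z\ge\sg+\ep$.
\end{enumerate}
In (iii), for any initial conditions as in Definition~\ref{def:S} and with the corresponding sign,
\begin{equation}\label{eq:poc}
\lim_{N\to\infty}\avg\E\sup_{s\in[t_N,T]}|X^i_s-\bar X^i_s|^2=0,
\end{equation}
where the $\bar X^i$ are the independent solutions of $d\bar X^i_s=-DH(Du^\pm(s,\bar X^i_s))\,ds+dB^i_s$ with the same initial positions as the $X^i$.
\end{theorem}

\begin{proof}
The terms $o(\tau)$ below are uniform in $m$ and $\delta$.

\smallskip\noindent
\emph{Step 1: The equilibria.} We have $\la\mu^\pm_T,\psi\ra=\tau(\beta^\pm-z)+o(\tau)$. If $z\le\beta^+-\ep$ and $\tau$ is small, then $\la\mu^+_T,\psi\ra\ge\delta$. So $G(\cdot,\mu^+_T)-g^+$ is constant, and $\mu^+$ is an equilibrium flow. The argument for $\mu^-$ is the same.

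\smallskip\noindent
\emph{Step 2: The control problem.} For a feedback $\al$ with flow $\mu$, let
\[
J^-(\al)=\int_t^T\la\mu_s,H^*(\al_s)\ra\,ds,\qquad J^+(\al)=J^-(\al)-\la\mu_T,\psi\ra .
\]
These are standard control problems. By verification, their unique optimal flows are $\mu^-$ and $\mu^+$, and their values are $j^-=\la m,u^-(t,\cdot)\ra$ and $j^+=\la m,u^+(t,\cdot)\ra-\la m_0,\kappa\ra$. By \eqref{eq:upm} and \eqref{eq:RH},
\[
j^+-j^-=\tau(z-\sco)+o(\tau).
\]
Convexity of $\Gamma$ gives $J\le\min(J^-,J^+)$.

Let $z\le\sco-\ep$, so that $j^+<j^--\delta$ for small $\tau$. If $\la\mu_T,\psi\ra\le\delta$, then $J(\al)\ge J^-(\al)-\delta>j^+$. Otherwise $J(\al)=J^+(\al)$. Hence $J$ and $J^+$ have the same minimizers. If instead $z\ge\sco+\ep$, then $j^-<j^+-\delta$. Now $J(\al)\ge J^+(\al)-\delta>j^-$ when $\la\mu_T,\psi\ra\ge-\delta$, and $J(\al)=J^-(\al)$ otherwise. This proves (ii).

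\smallskip\noindent
\emph{Step 3: The outcome of the game.} Take $R$ and $\eta$ from Lemma~\ref{lem:barrier}, applied with $A$ and $\ep/2$, and let $t_1=T$. By \eqref{eq:threshold},
\[
G(\cdot,\mu^N_T)-g^{\phi_T}=\la\mu^N_T-m_0,\kappa\ra\,\chi(\mu^N_T).
\]
By Remark~\ref{rem:tight}, on $[T-\tau,T]\times\cd^N$ we therefore have
\[
\ce\le\frac\tau4+\E\big|\la\mu^N_T-m_0,\kappa\ra\big|\le C(1+R)\tau+CN^{-1/2}.
\]
The constants here and in Proposition~\ref{prop:feedback} do not depend on $\delta$. So there is $\tau_0$, independent of $\delta$, such that \eqref{eq:eta} holds for $\tau\le\tau_0$ and large $N$.

We may assume that $\tau_0\le\ep/2$, so that $\delta\le\ep\tau/2$. Then $\phi(T,\bx)=1$ if $\la m^N_\bx,\psi\ra\ge\ep\tau/2$, and $\phi(T,\bx)=0$ if $\la m^N_\bx,\psi\ra\le-\ep\tau/2$. Lemma~\ref{lem:barrier} with $a=\pm\ep/2$ shows that $\E\chi(\mu^N_T)\to1$ if $z\le\sg-\ep$, and that $\E\chi(\mu^N_T)\to0$ if $z\ge\sg+\ep$.

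\smallskip\noindent
\emph{Step 4: The trajectories.} Suppose that $\E\chi(\mu^N_T)\to1$. Let $\omega$ solve $\cl\omega=0$ with $\omega(T,\bx)=\la m^N_\bx-m_0,\kappa\ra$. It is bounded, so $\sum_i\E\int|D_i\omega|^2\le C$. Put $r^i=v^i-u_i^+-\omega$. Then
\[
|r^i(T,\bX_T)|\le C\big(1-\chi(\mu^N_T)\big)+\ep_N,
\]
and by \eqref{eq:Luv},
\[
|\cl r^i|\le\tfrac L2|p^i-Du_i^+|^2+\ep_N\le L|D_ir^i|^2+L|D_i\omega|^2+\ep_N .
\]
Lemma~\ref{lem:cosh} gives $\avg\E\int|\nabla r^i|^2\to0$. Hence $\avg\E\int|\al^i-DH(Du_i^+)|^2\to0$. Since $DH(Du^+)$ is Lipschitz in $x$, Gronwall's lemma yields \eqref{eq:poc}. The law of large numbers for the $\bar X^i$ then gives $\mu^N\to\mu^+$ in probability. If $\E\chi(\mu^N_T)\to0$, the same argument applies to $r^i=v^i-u_i^-$.
\end{proof}

\begin{corollary}\label{cor:counter}
Let $d=1$ and let $H$ be as in case (a) or quadratic. Take $\psi(x)=\frac1{40}\cos2\pi x$, and $\kappa=0$ or $\kappa=\psi$. There are $\delta>0$, $t<T$ and a nonempty open set $\mathcal O\subset\cp$ such that, for the game \eqref{eq:threshold} and every $m\in\mathcal O$:
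\begin{enumerate}
\item[(i)] the control problem from $(t,m)$ has a unique optimal flow $\mu^-$;
\item[(ii)] whenever $m^N_{\bx^N}\to m$, the empirical flows of the $N$-agent equilibria from $(t,\bx^N)$ converge in probability to an equilibrium flow $\mu^+\ne\mu^-$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $m_0=\frac23\delta_{1/6}+\frac13\delta_{1/2}$. Then $\la m_0,\psi\ra=0$, so $\theta(T,\cdot)=-\psi$ for both choices of $\kappa$. The only atom of $m_0$ at which $D\psi\ne0$ is $1/6$, and there $\theta=-\frac1{80}$. By Lemma~\ref{lem:profile}(ii), $\sco<\sg$.

Fix $z_0\in(\sco,\sg)$ and $\ep\in(0,1)$ with $\sco+\ep<z_0<\sg-\ep$. For a suitable $x\in\{0,\frac12\}$ and $r=40|z_0|\tau$, the measure $m=(1-r)m_0+r\delta_x$ has $z=z_0$. It satisfies $\|m-m_0\|<A\tau$ for a constant $A$ independent of $\tau$. Take $\tau$ small, $\delta=\tau^2$ and
\[
\mathcal O=\big\{m:\ \|m-m_0\|<A\tau,\ \ \sco+\ep<z<\sg-\ep\big\}.
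\]
Theorem~\ref{thm:poc} gives the result. The two flows differ because $\la\mu^+_T,\psi\ra>0>\la\mu^-_T,\psi\ra$.
\end{proof}

\begin{remark}
The set $\mathcal O$ is weakly open, so it contains measures with smooth positive densities. By conditioning, the conclusion also holds for initial positions sampled independently from $m\in\mathcal O$. The data $H$, $G$ and $T-t$ do not depend on $N$.
\end{remark}

\begin{remark}
The choice $\kappa=\psi$ is the usual normalization $\la m,G(\cdot,m)\ra=0$ of the derivative of $\cg$. With this choice, Assumption~\ref{hyp:N} is satisfied by $F^i=0$ and the exact marginal costs
\[
G^i(\bx)=N\big(\cg(m^N_\bx)-\cg(m^{N,i}_\bx)\big).
\]
The cost of agent $i$ then differs from $N$ times the planner's cost by terms that involve only the other agents. So the planner's optimal control is an open-loop Nash equilibrium of this game. The Markov equilibrium of the same game nevertheless converges to a flow that is not optimal.
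\end{remark}

\begin{corollary}\label{cor:either}
Assume case (a), and let $A\ge1$ and $\ep\in(0,1)$. There are constants $c^+$, $c^-$ and $\tau_0>0$ with the following property. Let $\tau$, $\delta$, $m$, $t$ and $z$ be as in Theorem~\ref{thm:poc}, with $\beta^-+\ep\le z\le\beta^+-\ep$. Then the game \eqref{eq:threshold} with $\kappa\equiv c^\pm$ has $\cs(t,m)=\{\mu^\pm\}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:profile}(iv), we can choose $c^+$ so that $\sg>\beta^+-\ep/2$, and $c^-$ so that $\sg<\beta^-+\ep/2$. Apply Theorem~\ref{thm:poc}(iii) to both games, with $\ep/2$ in place of $\ep$.
\end{proof}

These two games have the same potential, the same $D_xG$ and the same mean field equilibrium flows. No criterion expressed in terms of these objects alone can therefore identify the limit of the Markov equilibria.

\end{document}
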